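\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem*{Hyp}{Hypothesis $(\mathcal H)$}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\Lip}{Lip}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\N}{\mathcal N}
\newcommand{\Nt}{\widetilde{\mathcal N}}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\g}{\mathfrak g}
\newcommand{\lf}{\mathfrak l}
\newcommand{\q}{\mathbf q}
\newcommand{\1}{\mathbf 1}
\newcommand{\HH}{$(\mathcal H)$}

\title[The Regularity problem and uniform rectifiability]{The Regularity Problem in Higher Codimension and Uniform Rectifiability}
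\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma\subset\R^n$ be Ahlfors regular of dimension $d<n-1$. When $\Gamma$ is uniformly rectifiable, we solve the Regularity problem in $\R^n\setminus\Gamma$, in $L^p$ for some $p>1$, for all degenerate elliptic operators whose matrix satisfies the Dahlberg-Kenig-Pipher condition. Neither smallness nor a block structure is required. The admissible exponents are exactly the conjugates of those of the adjoint Dirichlet problem, and any given $p$ is admissible if the Carleson constants are small.

Conversely, solvability for one exponent and one operator with measurable coefficients forces $d$ to be an integer and $\Gamma$ to be uniformly rectifiable.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Dirichlet problem asks for non-tangential control of a solution by the $L^p$ norm of its boundary values. The Regularity problem asks for the same control of the full gradient when the data have one derivative in $L^p$.

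In codimension one, both problems are well understood for Dahlberg-Kenig-Pipher (DKP) operators. On Lipschitz domains, the first was solved in \cite{KP01}, and the second in \cite{DPR} for small constants and in \cite{DHP} for large ones. For uniformly rectifiable boundaries, the Regularity problem was reduced to the Dirichlet problem in \cite{MT} for the Laplacian and in \cite{MPT} for DKP operators.

A boundary of lower dimension calls for the degenerate operators of David, Feneuil and Mayboroda \cite{DFM}. For the model operator, the Dirichlet problem is solvable outside small Lipschitz graphs \cite{DFM2}, and more generally outside uniformly rectifiable sets \cite{DM,F1}. The converse is false \cite{DEM}.

Much less is known about the Regularity problem. Dai, Feneuil and Mayboroda \cite{DaFM} solved it in $L^2$ on $\R^n\setminus\R^d=\{(y,t):t\ne0\}$ for small Carleson perturbations of the matrices
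\begin{equation}\label{block}
B=\begin{pmatrix}B_1&B_2\frac{t}{|t|}\\ \frac{t^T}{|t|}B_3&b_4I\end{pmatrix},
\end{equation}
where $|t||\nabla(B_1,B_2,B_3,b_4)|$ has a small Carleson norm. They deduced the case of the model operator outside a Lipschitz graph with small constant. Feneuil \cite{F2} removed the smallness for flat boundaries, with some $p>1$ in place of $2$. As far as we know, the problem was open outside a general Lipschitz graph, and for a general DKP matrix even the Dirichlet problem was open (see the discussion in \cite{FL}). In this paper we remove these restrictions and determine the boundaries on which the Regularity problem can be solved.

We turn to the definitions. Let $0<d<n-1$ and $k=n-d$. Let $\Gamma\subset\R^n$ be the support of a measure $\sigma$ such that
\[
C_0^{-1}r^d\le\sigma(B(x,r))\le C_0r^d\qquad(x\in\Gamma,\ r>0).
\]
Set $\Omega=\R^n\setminus\Gamma$, $\delta=\dist(\cdot,\Gamma)$ and $w=\delta^{1-k}$. Fix $\beta>0$. The smooth distance
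\[
D(X)=\Big(\int_\Gamma|X-y|^{-d-\beta}d\sigma(y)\Big)^{-1/\beta}
\]
is comparable to $\delta$. Our operators are $L=-\diver(\A\nabla)$ with $\A=D^{1-k}A$, where $A$ is real and measurable, and
\begin{equation}\label{ellip}
A\xi\cdot\xi\ge\lambda|\xi|^2,\qquad |A\xi|\le\lambda^{-1}|\xi|\qquad(\xi\in\R^n).
\end{equation}
The model operator corresponds to $A=I$. For $f\in\Lip_c(\Gamma)$, let $u_f$ be the solution with boundary values $f$.

Put $\N v(x)=\sup\{|v(X)|:|X-x|<2\delta(X)\}$. Define $\Nt v$ in the same way, with $|v(X)|$ replaced by the $L^2$ average of $v$ on $B(X,\delta(X)/2)$. A Haj\l asz gradient of $f$ is a function $\g\ge0$ such that $|f(x)-f(y)|\le|x-y|(\g(x)+\g(y))$ for $x,y$ outside a $\sigma$-null set. For $1<p<\infty$, the Dirichlet and Regularity problems are {\bf solvable in $L^p$} if, respectively,
\[
(D_p)_L\quad\|\N u_f\|_p\le C\|f\|_p,\qquad\qquad(R_p)_L\quad\|\Nt(\nabla u_f)\|_p\le C\|\g\|_p
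\]
for all $f\in\Lip_c(\Gamma)$ and all Haj\l asz gradients $\g$ of $f$. The norms are those of $L^p(\sigma)$. On a plane or a Lipschitz graph $\inf\|\g\|_p\approx\|\nabla f\|_p$, so this is the usual problem.

We write $F\in CM(\kappa)$ if $\int_{B(x,r)}|F|^2\delta^{-k}dX\le\kappa^2r^d$ for all $x\in\Gamma$ and $r>0$. We say that $A$ is a {\bf DKP matrix} if $A=B+C$ with $\delta|\nabla B|+|C|\in CM(\kappa)$ for some $\kappa<\infty$.

The following hypothesis covers both DKP matrices and \eqref{block}. Suppose that $d$ is an integer. For a $d$-plane $P$, let $\pi_P$ be the orthogonal projection onto $P$ and $t_P(X)=X-\pi_PX$. A {\em model} is a triple $(P,\mu,M)$, where $\mu$ is a positive multiple of $\mathcal H^d|_P$ and $M$ is a $\lambda^{-1}$-Lipschitz matrix function on the unit sphere of $P^\perp$ which satisfies \eqref{ellip}. Put
\begin{gather*}
\dist_{x,r}(\sigma,\mu)=r^{-d-1}\sup\Big\{\int\varphi\,d(\sigma-\mu):\ \Lip\varphi\le1,\ \operatorname{supp}\varphi\subset B(x,r)\Big\},\\
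\gamma(x,r)=\inf_{(P,\mu,M)}\Big\{\dist_{x,r}(\sigma,\mu)+\Big(r^{-n}\int_{\W(x,r)}\Big|A-M\Big(\frac{t_P}{|t_P|}\Big)\Big|^2dX\Big)^{1/2}\Big\},
\end{gather*}
where $\W(x,r)=\{X\in B(x,r):\delta(X)>10^{-6}r\}$.

\begin{Hyp}
The dimension $d$ is an integer, and there is $\kappa<\infty$ such that
\[
\int_0^r\int_{B(x,r)}\gamma(y,s)^2\,d\sigma(y)\frac{ds}s\le\kappa^2r^d\qquad(x\in\Gamma,\ r>0).
\]
\end{Hyp}

Here are the main results. We write $p'=p/(p-1)$ and $L^*=-\diver(\A^T\nabla)$.

\begin{Th}\label{T1}
Assume \HH.
\begin{enumerate}
\item There is $p>1$ such that $(R_p)_L$ holds.
\item For every $p\in(1,\infty)$, $(R_p)_L$ holds if and only if $(D_{p'})_{L^*}$ holds.
\item For every $p\in(1,\infty)$, there is $\kappa_0>0$, depending only on $p,n,d,C_0,\lambda,\beta$, such that $(R_p)_L$ holds whenever $\kappa\le\kappa_0$.
\end{enumerate}
\end{Th}

\begin{Th}\label{T2}
Let $0<d<n-1$ be real, and let $A$ be any measurable matrix satisfying \eqref{ellip}. If $(R_p)_L$ holds for some $p\in(1,\infty)$, then $d$ is an integer and $\Gamma$ is uniformly rectifiable.
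\end{Th}

\begin{Cor}\label{C1}
Let $A$ be a DKP matrix, for instance $A=I$. The Regularity problem for $L$ is solvable in $L^p$ for some $p\in(1,\infty)$ if and only if $d$ is an integer and $\Gamma$ is uniformly rectifiable.
\end{Cor}

The results of \cite{DaFM} for $d<n-1$ are the case $p=2$ of the next corollary.

\begin{Cor}\label{C2}
Let $1<p<\infty$ and $\sigma=\mathcal H^d|_\Gamma$. For $\kappa$ small enough, $(R_p)_L$ holds in each of the following cases.
\begin{enumerate}
\item $\Gamma=\R^d$ and $A=B+C$ with $C\in CM(\kappa)$, where either $|t||\nabla B|\in CM(\kappa)$, or $B$ has the form \eqref{block} and $|t||\nabla(B_1,B_2,B_3,b_4)|\in CM(\kappa)$.
\item $A=I$ and $\Gamma$ is the graph of a $\kappa$-Lipschitz map from $\R^d$ to $\R^k$.
\end{enumerate}
\end{Cor}

The contrast with the Dirichlet problem is clearest when $A=I$ and $\beta=n-d-2>0$. Then $(D_q)_L$ holds for all $q$ on every Ahlfors regular set \cite{DEM}. By our theorems, $(R_p)_L$ holds for all $p$ if $\Gamma$ is uniformly rectifiable, and for no $p$ otherwise. Note that Corollary \ref{C1} uses the weight $D^{1-k}$, as in \cite{DFM2,DM,F1,DaFM}. We do not claim solvability for the weight $\delta^{1-k}$.

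In codimension one, Gallegos \cite{Ga} obtained geometric obstructions to the Regularity problem. An analogue of Theorem \ref{T2} in that codimension, due to Merlo and Mourgoglou, is announced in Merlo's paper on the WALA conjecture \cite{Me}. We do not use these results.

\subsection{Remarks on the proofs}

\subsubsection{Correctors}
We neither flatten the boundary nor differentiate the equation. For each model, we find solutions of linear growth by solving an equation on a sphere. Gluing them produces functions whose flux is divergence free up to a Carleson error. Correctors and skew-symmetric flux correctors are borrowed from homogenization \cite{JKO}. The use of the Newtonian field of $\sigma$ is suggested by \cite{DEM}.

\subsubsection{Duality}
One of these functions imitates the Green function, and comparing the two gives the Dirichlet problem. Comparisons of this kind, with $D$ as the imitation, appear in \cite{F1,DFM3}. The other functions are almost-solutions with Lipschitz boundary values. We pair them with solutions of an adjoint Poisson problem, following the strategy of \cite{KP95,MT,MPT}. For the Poisson problem in higher codimension, see \cite{DaFM2,Ma}.

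\subsubsection{The converse}
If $\Gamma$ is not uniformly rectifiable, then at many scales $\sigma$ has fewer than $d$ directions of translation invariance. We show that a function which oscillates in the other directions can be corrected at finer scales so that its gradient almost vanishes on $\Gamma$. Random sums of such functions contradict $(R_p)$. The idea of perturbing transversally to the invariant directions is that of \cite{AM,Me}. We replace the width functions used there by a monotone family of effective matrices, similar to those of \cite{AS}.

\section{Elliptic Theory and Approximating Planes}

Implicit constants depend on $n,d,C_0,\lambda,\beta$ and on the exponents. In Proposition \ref{approx}(b) and Section \ref{Sreg}, they may also depend on $\kappa$ and on the solvability constants. A {\em boundary ball} is a ball centered on $\Gamma$, and $\M$ is the uncentered maximal operator of $(\Gamma,\sigma)$. We change the aperture of cones freely, since this changes the $L^p$ norms of $\N$ and $\Nt$ by bounded factors. We also use Carleson's inequality: for a boundary ball $B$,
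\begin{equation}\label{carl}
\int_B|F|^2|v|\,\delta^{-k}dX\lesssim\kappa^2\int_{CB}\N v\,d\sigma\qquad\text{if }F\in CM(\kappa).
\end{equation}

\subsection{Elliptic theory}
The following facts hold under \eqref{ellip} alone. See \cite{DFM}, and \cite{DEM,DaFM2,MP} for the pole at infinity and the reverse H\"older criterion.

\smallskip
(E1) The domain $\Omega$ has corkscrew points and Harnack chains, and $\int_{B(x,r)}w\approx r^{d+1}$ for $x\in\Gamma$. Solutions satisfy the interior Caccioppoli, Moser and Harnack inequalities. A function $u$ in $W=\{u\in L^1_{loc}:\nabla u\in L^2(w)\}$ has a trace $f$, and
\[
\|f\|_{1/2}^2:=\iint\frac{|f(x)-f(y)|^2}{|x-y|^{d+1}}d\sigma(x)d\sigma(y)\lesssim\int|\nabla u|^2w.
\]
The space $W_0$ of functions with zero trace is the closure of $C_c^\infty(\Omega)$. The function $u_f$ is the unique solution in $W$ with trace $f$, and it is continuous on $\R^n$.

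\smallskip
(E2) Let $\omega_*^X$ be the elliptic measure of $L^*$, and let $x\in\Gamma$. If $0\le h\le r^{-n-1}$ is supported in $B(x,10r)\cap\{\delta\ge r/4\}$, then the solution $v\in W_0$ of $L^*v=h$ is continuous and $0\le v(X)\lesssim r^{-d}\omega^X_*(B(x,r))$. This follows from the bounds on the Green function and its comparison with $\omega_*^X$.

\smallskip
(E3) There are a positive solution $G$ of $LG=0$ that vanishes on $\Gamma$ and a doubling measure $\omega$ on $\Gamma$, the elliptic measure of $L^*$ with pole at infinity, such that
\[
G(X)\approx\delta(X)\,\Theta(x,\delta(X))\quad\text{if }|X-x|\lesssim\delta(X),\qquad\Theta(x,r):=r^{-d}\omega(B(x,r)).
\]
A positive solution that vanishes on $\Gamma\cap CB$, with $C$ large, is comparable on $B$ to a multiple of $G$. Finally, $(D_{p'})_{L^*}$ holds if and only if $\omega\in RH_p$. This means that $\omega\ll\sigma$ and $(\fint_B(d\omega/d\sigma)^pd\sigma)^{1/p}\lesssim\omega(B)/\sigma(B)$ for all boundary balls.

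\subsection{Approximating planes}
Tolsa's theorem \cite{To} says that, for integer $d$, the set $\Gamma$ is uniformly rectifiable if and only if the numbers $\alpha(x,r)=\inf_\mu\dist_{x,r}(\sigma,\mu)$ satisfy the Carleson condition in \HH. In particular, \HH{} implies uniform rectifiability. We assume \HH{} until the end of Section \ref{Sreg}.

For each $\ell\in2^{\mathbb Z}$, choose a maximal $\ell$-separated subset of $\Gamma$. We index the resulting pairs by $Q=(x_Q,\ell_Q)$ and set $\Delta_Q=\Gamma\cap B(x_Q,\ell_Q)$,
\[
U_Q=\{X\in B(x_Q,10\ell_Q):\ell_Q/4<\delta(X)<4\ell_Q\},\qquad\|F\|_Q^2=\ell_Q^{-n}\int_{U_Q}|F|^2.
\]
The sets $U_Q$ cover $\Omega$ with bounded overlap. We call $Q$ and $Q'$ neighbors, and write $Q\sim Q'$, if $Q=Q'$ or $U_Q\cap U_{Q'}\ne\emptyset$. Choose for each $Q$ a parent of size $2\ell_Q$ whose center is within $2\ell_Q$ of $x_Q$. Let $Q_j$ be the $j$-th ancestor of $Q$. We say that $(\rho_Q)$ is {\em $K$-packed} if
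\[
\sum_{x_Q\in B(x,r),\ \ell_Q\le r}\rho_Q^2\ell_Q^d\le K^2r^d\qquad(x\in\Gamma,\ r>0).
\]

Pick $(x,r)\in\Delta_Q\times[10^4\ell_Q,2\cdot10^4\ell_Q]$ at which $\gamma^2$ does not exceed its average over this set, and put $\gamma_Q=\gamma(x,r)$. Then $(\gamma_Q)$ is $C\kappa$-packed. Call $Q$ {\em flat} if $\gamma_Q\le\epsilon_0$, where $\epsilon_0$ is a small constant. By compactness, the infimum is then attained by a model $(P_Q,\mu_Q,M_Q)$, with $\mu_Q=c_Q\mathcal H^d|_{P_Q}$. We write $\pi_Q$ and $t_Q$ for the associated maps.

Test $\sigma-\mu_Q$ against bump functions, and against their products with the distance to a plane, as in \cite[Section 3]{To}. This shows that $c_Q\approx1$, and that $\Gamma$ and $P_Q$ are within $\ell_Q/100$ of each other in $B(x_Q,5000\ell_Q)$. It also gives
\begin{equation}\label{planes}
|c_Q-c_{Q'}|+\ell_Q^{-1}\sup_{B(x_Q,100\ell_Q)}|\pi_Q-\pi_{Q'}|\lesssim\gamma_Q+\gamma_{Q'}
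\end{equation}
when $Q$ and $Q'$ are flat and $Q'$ is a neighbor or the parent of $Q$. Define
\[
e_Q=\sum_{Q'\sim Q}\sum_{j\ge0}2^{-j\min(1,\beta)}\gamma_{Q'_j},\qquad V(X)=c_{n,d}\int_\Gamma\frac{X-y}{|X-y|^n}\,d\sigma(y).
\]
The constant $c_{n,d}$ is chosen so that $V=t_P/|t_P|^k$ when $\sigma=\mathcal H^d|_P$. The field $V$ is divergence free in $\Omega$, and $|V|\lesssim w$. For flat $Q$, the smooth distance associated with $\mu_Q$ is a multiple $\nu_Q|t_Q|$ of $|t_Q|$. We set $\A_Q=(\nu_Q|t_Q|)^{1-k}M_Q(t_Q/|t_Q|)$.

\begin{Lemma}\label{flat}
The sequence $(e_Q)$ is $C\kappa$-packed. If $Q$ is flat, then
\[
\|w^{-1}(\A-\A_Q)\|_Q+\sup_{U_Q}\,w^{-1}\big|V-c_Qt_Q|t_Q|^{-k}\big|\lesssim e_Q.
\]
\end{Lemma}

\begin{proof}
For fixed $j$, the sequence $(\gamma_{Q_j})_Q$ is $C\kappa\sqrt{1+j}$-packed. Indeed, each index is the $j$-th ancestor of at most $C2^{jd}$ indices, and on the top $j$ scales we use $\gamma_{Q_j}\lesssim\kappa$. Summing in $j$ gives the first claim.

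Let $Q$ be flat. We have
\[
\dist_{x_Q,100\cdot2^j\ell_Q}(\sigma,\mu_Q)\lesssim\gamma_{Q_0}+\dots+\gamma_{Q_j}.
\]
This follows from \eqref{planes} if all the $Q_i$ are flat. Otherwise the right side is at least $\epsilon_0$, while the left side is bounded. Let $K$ be a smooth kernel, homogeneous of degree $-d-\beta'$, with $\beta'\ge\min(1,\beta)$. A point $X\in U_Q$ is at distance at least $\ell_Q/5$ from both supports. Cutting $K$ into dyadic annuli therefore gives
\[
\Big|\int K(X-y)\,d(\sigma-\mu_Q)(y)\Big|\lesssim\ell_Q^{-\beta'}\sum_{j\ge0}2^{-j\beta'}\sum_{i\le j}\gamma_{Q_i}\lesssim\ell_Q^{-\beta'}e_Q.
\]
Apply this to the kernels of $V$ and of $D^{-\beta}$, and use $\|A-M_Q(t_Q/|t_Q|)\|_Q\lesssim\gamma_Q$.
\end{proof}

\section{The Cell Problem on the Sphere}

In this section $X=(y,t)\in\R^d\times\R^k$, $\theta=t/|t|\in\Sp=\Sp^{k-1}$, and $\A_0=|t|^{1-k}M(\theta)$, where $M$ is Lipschitz and elliptic. Since $k\ge2$, the sphere is connected. We regard $\R^d$ and $\R^k$ as subspaces of $\R^n$, and decompose a field $j$ on $\Sp$ as $j^y+j^{\tan}+(j\cdot\theta)\theta$, with $j^y\in\R^d$ and $j^{\tan}$ tangent to $\Sp$. For a matrix field, $(\diver\Sigma)_i=\sum_l\partial_l\Sigma_{il}$.

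\begin{Lemma}\label{cell}
Let $b\in\R^d$ and $c\in\R$. There is a unique $\phi\in H^1(\Sp)$ such that $j=M(b+\phi\theta+\nabla_\Sp\phi)$ satisfies
\begin{equation}\label{celleq}
\diver_\Sp j^{\tan}=0,\qquad\fint_\Sp j\cdot\theta=c.
\end{equation}
Put $Y=j^y-\nabla_\Sp\Delta_\Sp^{-1}(j\cdot\theta-c)$. Then the following hold.
\begin{enumerate}
\item The norms of $\phi$, $\nabla_\Sp\phi$, $j$ and $Y$ in $L^\infty\cap H^1$ are at most $C(|b|+|c|)$.
\item If $b=0$ and $c>0$, then $\phi\approx c$.
\item For two sets of data with $|b|,|c|,|b'|,|c'|\lesssim1$,
\[
\|\phi-\phi'\|_{L^2}+\|Y-Y'\|_{L^2}\lesssim\|M-M'\|_{L^2}+|b-b'|+|c-c'|.
\]
\item Let $\lf$ be an affine function on $\R^d$ with gradient $b$, and put
\[
F=\lf(y)+|t|\phi(\theta),\quad\Sigma=|t|^{1-k}(Y\otimes t-t\otimes Y),\quad Z=|t|^{1-k}j^{\tan}.
\]
Then $\A_0\nabla F=\diver\Sigma+Z+c\,t|t|^{-k}$. Moreover, $\varphi Z$ is divergence free whenever $\varphi$ depends only on $(y,|t|)$.
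\end{enumerate}
\end{Lemma}

\begin{proof}
Problem \eqref{celleq} is the variational problem on $H^1(\Sp)$ associated with the form
\[
\int_\Sp M(\phi\theta+\nabla_\Sp\phi)\cdot(\bar\zeta\theta+\nabla_\Sp\zeta),\qquad\bar\zeta=\fint_\Sp\zeta.
\]
This form is a compact perturbation of a coercive one, so uniqueness implies existence.

Let $\phi$ solve the first equation of \eqref{celleq} with $b=0$. Testing with $\zeta\min(\phi_+/\epsilon,1)$, where $\zeta\ge0$, and letting $\epsilon\to0$ shows that $\phi_+$ is a subsolution. The equation is in pure divergence form on a closed manifold. Testing with both $\zeta$ and $\max\zeta-\zeta$ therefore shows that $\phi_+$ is a solution. By Harnack's inequality, $\phi$ is zero or has a strict sign. If $\phi>0$, we test with $\log\phi$ and obtain
\[
\int_\Sp j\cdot\theta=\int_\Sp\phi^{-1}M(\phi\theta+\nabla_\Sp\phi)\cdot(\phi\theta+\nabla_\Sp\phi)>0.
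\]
So $\phi$ has the sign of $c$, and vanishes if $c=0$. This proves uniqueness.

The admissible matrices $M$ form a compact subset of $C(\Sp)$. Hence the inverse of the form is uniformly bounded. The $W^{2,q}$ estimates for Lipschitz coefficients give (1). Statement (2) follows from the sign of $\phi$, Harnack's inequality and $c\lesssim\|\phi\|_{H^1}\lesssim\sup\phi$. Subtracting two problems and using $\phi',\nabla_\Sp\phi'\in L^\infty$, we bound $\|\phi-\phi'\|_{H^1}$ by the right side of (3). The same bound follows for $j-j'$ and $Y-Y'$ in $L^2$.

For (4), note that $\A_0\nabla F=|t|^{1-k}j$. Since $Y\perp\theta$, Euler's identity gives
\[
\diver\Sigma=|t|^{1-k}\big(Y^y-(\diver_\Sp Y^{\tan})\,\theta\big)=|t|^{1-k}\big(j^y+(j\cdot\theta-c)\theta\big).
\]
The last assertion is the first equation of \eqref{celleq}, applied on each sphere.
\end{proof}

\section{Approximate Solutions}

An {\em atom} for a boundary ball $B$ is a $1$-Lipschitz function on $\Gamma$ that vanishes outside $B$. We call a field $J$ {\em admissible} if $|J|\lesssim w$ and $\diver J=0$ in $\Omega$. By (E1), we then have $\int J\cdot\nabla v=0$ for $v\in W_0$, provided that $J$ or $v$ has bounded support.

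\begin{Prop}\label{approx}
{\rm(a)} There are a Lipschitz function $g\approx\delta$, an admissible field $J$ and a bounded field $E\in CM(C\kappa)$ such that $\A\nabla g=J+wE$.

{\rm(b)} Let $a$ be an atom for $B$. There are a $C$-Lipschitz function $F$ on $\R^n$ equal to $a$ on $\Gamma$, an admissible field $J$ and a field $E\in CM(C)$, all supported in $CB$, such that $\A\nabla F=J+wE$.
\end{Prop}

\begin{proof}
{\bf Step 1: A partition of unity.} Take Lipschitz cut-offs $\1_{[0,4]}\le\zeta_1\le\1_{[0,5]}$ and $\1_{[0.9,2.1]}\le\zeta_2\le\1_{[1/2,3]}$. Put
\[
\widetilde\varphi_Q(X)=\zeta_1\big(|\pi_QX-\pi_Qx_Q|/\ell_Q\big)\,\zeta_2\big(|t_Q(X)|/\ell_Q\big)
\]
if $Q$ is flat, and $\widetilde\varphi_Q(X)=\zeta_1(|X-x_Q|/\ell_Q)\zeta_2(\delta(X)/\ell_Q)$ otherwise. These functions are supported in $U_Q$, and their sum is at least $1$ on $\Omega$. Let $\varphi_Q=\widetilde\varphi_Q/\sum_{Q'}\widetilde\varphi_{Q'}$.

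For flat $Q$, let $\overline\varphi_Q$ be the average of $\varphi_Q$ over the spheres on which $\pi_Q$ and $|t_Q|$ are constant. It is supported in $U_Q$, and
\begin{equation}\label{sym}
|\varphi_Q-\overline\varphi_Q|\lesssim e_Q.
\end{equation}
Indeed, if all neighbors $Q'$ of $Q$ are flat, then by \eqref{planes} each $\widetilde\varphi_{Q'}$ oscillates by $O(e_Q)$ on those spheres that meet the support of $\widetilde\varphi_Q$. Otherwise $e_Q\ge\epsilon_0$.

\smallskip
{\bf Step 2: The local pieces.} In case (a), put $\lf_Q=0$ and $\rho_Q=0$. In case (b), we choose affine functions $\lf_Q$ on $\R^n$ with $|\nabla\lf_Q|\le2$ such that
\[
\rho_Q=\ell_Q^{-d-1}\int_{B(x_Q,1000\ell_Q)}|a-\lf_Q|\,d\sigma
\]
is $C$-packed. This is the Dorronsoro estimate of \cite{DS}, and it can be seen as follows. The graph of $a$ is a bi-Lipschitz image of $\Gamma$ in $\R^{n+1}$, so Tolsa's theorem applies to it. Where its $\alpha$-number is small, the approximating plane has slope at most $2$, and so lies in the graph of a suitable $\lf_Q$. Testing against the distance to this plane bounds $\rho_Q$ by the $\alpha$-number. Elsewhere take $\lf_Q=a(x_Q)$.

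We now reset $\lf_Q=0$ when $B(x_Q,1000\ell_Q)$ misses $B$, or when $\ell_Q$ exceeds the radius $r_B$ of $B$. The packing is preserved, because $\rho_Q=0$ in the first case and $\rho_Q\lesssim(r_B/\ell_Q)^{d+1}$ in the second.

For flat $Q$, let $F_Q,\Sigma_Q,Z_Q$ be given by Lemma \ref{cell} for $\A_Q$ and $\lf_Q|_{P_Q}$. We take $c=c_Q$ in case (a) and $c=0$ in case (b). For the other $Q$, put $\Sigma_Q=0$ and $Z_Q=0$, with $F_Q=\ell_Q$ in case (a) and $F_Q=\lf_Q(x_Q)$ in case (b). On $U_Q$ we have
\begin{equation}\label{crude}
|\nabla F_Q|\lesssim1,\qquad|Z_Q|+|\diver\Sigma_Q|+\ell_Q^{-1}|\Sigma_Q|\lesssim w.
\end{equation}
Also on $U_Q$, $F_Q\approx\ell_Q$ in case (a), and $|F_Q-a(x_Q)|\lesssim\ell_Q$ in case (b).

\smallskip
{\bf Step 3: Comparison of neighbors.} Let $Q\sim Q'$ be flat. Write $\ell=\ell_Q$ and $e=e_Q+\rho_Q+\rho_{Q'}$. We claim that
\begin{equation}\label{neigh}
\ell^{-1}\|\1_{U_{Q'}}(F_Q-F_{Q'})\|_Q+\ell^{k-2}\|\1_{U_{Q'}}(\Sigma_Q-\Sigma_{Q'})\|_Q\lesssim e.
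\end{equation}
By \eqref{planes}, a rigid motion $T$ maps $P_Q$ onto $P_{Q'}$ and moves the points of $B(x_Q,100\ell)$ by $O((\gamma_Q+\gamma_{Q'})\ell)$. Pull back $\A_{Q'},F_{Q'},\Sigma_{Q'}$ by $T$. Since $M_{Q'}$ and $F_{Q'}$ are Lipschitz and $Y$ is in $H^1$, this changes each of them by $O(e)$ in the normalized $L^2$ norm, away from the planes. The pull-backs are again given by Lemma \ref{cell}, now over $P_Q$. By part (3) of that lemma, it remains to compare the data.

The annular region $\{|\pi_QX-\pi_Qx_Q|<\ell<|t_Q(X)|<2\ell\}$ lies in both regions $\W(x,r)$ used to define $\gamma_Q$ and $\gamma_{Q'}$. On it, both $M_Q$ and $M_{Q'}$ are $O(e)$-close to $A$ in $L^2$ average. Also $|c_Q-c_{Q'}|+|\nu_Q-\nu_{Q'}|\lesssim e$ by \eqref{planes}. So the two angular matrices differ by $O(e)$ in $L^2(\Sp)$, and the two values of $c$ differ by $O(e)$.

Finally, $\int_{\Delta_Q}|\lf_Q-\lf_{Q'}|\,d\sigma\lesssim e\ell^{d+1}$. The integrand is Lipschitz, so after inserting a cut-off we may replace $\sigma$ by $\mu_Q$ at the cost $O(\gamma_Q\ell^{d+1})$. Since $\lf_Q-\lf_{Q'}$ is affine, it is $O(e\ell)$ on $P_Q\cap B(x_Q,100\ell)$, and its gradient along $P_Q$ is $O(e)$. This proves \eqref{neigh}.

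\smallskip
{\bf Step 4: Gluing.} Let $\iota=1$ in case (a) and $\iota=0$ in case (b). Define
\[
F=\sum_Q\varphi_QF_Q,\qquad J=\iota V+\sum_{Q\text{ flat}}\big(\diver(\varphi_Q\Sigma_Q)+\overline\varphi_QZ_Q\big),
\]
and $E=w^{-1}(\A\nabla F-J)$. In case (a) we take $g=F$. Since $\Sigma_Q$ is skew-symmetric, $J$ is divergence free by Lemma \ref{cell}(4). By Step 2, $|J|\lesssim w$, the fields $\nabla F$ and $E$ are bounded, and $F$ has the stated boundary behavior. In case (b), all three are supported in $CB$.

Fix $R$ such that all its neighbors are flat. On $U_R$, Lemma \ref{cell}(4) and $\sum\nabla\varphi_Q=0$ give
\begin{multline*}
wE=\sum_{Q\sim R}\Big\{\varphi_Q(\A-\A_Q)\nabla F_Q+\iota\varphi_Q\big(c_Qt_Q|t_Q|^{-k}-V\big)+(\varphi_Q-\overline\varphi_Q)Z_Q\\
+\big[(F_Q-F_R)\A-(\Sigma_Q-\Sigma_R)\big]\nabla\varphi_Q\Big\}.
\end{multline*}
Lemma \ref{flat} and \eqref{sym}--\eqref{neigh} yield $\|E\|_R\lesssim\sum_{Q\sim R}(e_Q+\rho_Q)$. This also holds if $R$ has a neighbor that is not flat, because then $e_R\ge\epsilon_0$. The Carleson bounds follow from the packing of $(e_Q)$ and $(\rho_Q)$.
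\end{proof}

\section{The Dirichlet Problem for the Adjoint}

\begin{Prop}\label{dir}
There is $s_0>1$ such that $\omega\in RH_{s_0}$. Given $p\in(1,\infty)$, we have $\omega\in RH_p$ if $\kappa$ is small enough.
\end{Prop}

\begin{proof}
Take $g,J,E$ from Proposition \ref{approx}(a) and put $H=G/g$. By (E3), $H(X)\approx\Theta(x,\delta(X))$ when $|X-x|\lesssim\delta(X)$. For $T\ge0$ define the nondecreasing function
\[
\Xi_s(T)=\sup_{x_0\in\Gamma,\,r_0>0}\ \Theta(x_0,r_0)^{-s}\fint_{B(x_0,r_0)}\ \sup_{e^{-T}r_0\le r\le r_0}\Theta(x,r)^s\,d\sigma(x).
\]
We let $s$ range over $[-1,0)$ or over a fixed compact subset of $(1,\infty)$. The constants below are uniform in $s$ and independent of $\kappa$. By doubling, $\Xi_s(T)\le Ce^{C|s|T}$.

Fix a boundary ball $B$, normalized to have $r_0=1$ and $\Theta(x_0,1)=1$. For $r\le r'$, doubling gives $\Theta(x,r')\approx\fint_{B(x,r')}\Theta(\cdot,r)\,d\sigma$. Therefore
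\begin{equation}\label{max}
\int_B\sup_{r\le r'\le1}\Theta(x,r')^s\,d\sigma\lesssim\int_{2B}\Theta(x,r)^s\,d\sigma.
\end{equation}
For $s>1$, this is the maximal theorem in $L^s$. For $s<0$, apply Jensen's inequality with the exponent $s/2$ and then the maximal theorem in $L^2$. In particular, for $s>1$, $\Xi_s$ is bounded if and only if $\omega\in RH_s$.

\smallskip
{\bf Step 1: An identity.} Let $\psi=\psi_0^2$, where $\psi_0$ is Lipschitz with compact support in $\Omega$. Test $LG=0$ with $s\psi H^{s-1}$. Use $\nabla G=H\nabla g+g\nabla H$, $\A\nabla g=J+wE$ and $\int J\cdot\nabla(\psi H^s)=0$. The result is
\begin{multline*}
\int H^s\A\nabla g\cdot\nabla\psi+s(s-1)\int\psi gH^{s-2}\A\nabla H\cdot\nabla H\\
=-(s-1)\int H^swE\cdot\nabla\psi-s(s-1)\int\psi H^{s-1}wE\cdot\nabla H-s\int gH^{s-1}\A\nabla H\cdot\nabla\psi.
\end{multline*}
Since $s(s-1)>0$, the Cauchy-Schwarz inequality lets us absorb $\nabla H$:
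\begin{equation}\label{ident}
\int H^s\A\nabla g\cdot\nabla\psi\lesssim|s|\int\psi H^s|E|^2\delta^{-k}+\int H^s|\nabla\psi_0|^2\delta w+\int H^s|E||\nabla\psi|w.
\end{equation}

\smallskip
{\bf Step 2: A recursive inequality.} Let $T_0$ be large and $\rho=e^{-T}$. Take $\psi_0=\zeta\,\eta(g)$, where $\1_{3B}\le\zeta\le\1_{4B}$ is a cut-off. The function $\eta$ is $0$ below $\rho e^{-T_0}$, is $1$ above $\rho$, and is affine in $\log g$ in between. Thus $|\nabla\eta(g)|\lesssim(T_0\delta)^{-1}$ on the layer $\mathcal Y=4B\cap\{\rho e^{-T_0}<g<\rho\}$. Fubini's theorem and \eqref{carl} give
\begin{gather*}
\int_{4B}H^sw\lesssim I:=\int_0^\infty e^{-\tau}\Xi_s(\tau)\,d\tau,\qquad\int_{\mathcal Y}H^s\delta^{-k}\lesssim T_0\,\Xi_s(T+T_0),\\
\int_{4B\cap\{g>\rho e^{-T_0}\}}H^s|E|^2\delta^{-k}\lesssim\kappa^2\,\Xi_s(T+T_0).
\end{gather*}
Hence the right side of \eqref{ident} is at most a constant times
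\[
I+\big(|s|\kappa^2+(1+\kappa)T_0^{-1/2}\big)\Xi_s(T+T_0).
\]
By ellipticity, the left side is at least
\[
\frac c{T_0}\int_{\mathcal Y\cap3B}\eta(g)H^s|\nabla g|^2\delta^{-k}-CI.
\]
Because $g\approx\delta$, for each $x\in\Gamma$ and $r>0$ the region $B(x,Cr)\cap\{\delta>r/C\}$ contains a Harnack chain along which $g$ increases by $r$. By Poincar\'e's inequality, the integral of $|\nabla g|^2$ over this region is at least $cr^n$. Use this for $x\in2B$ and $\rho e^{-T_0/3}<r<\rho e^{-T_0/6}$, and integrate against $d\sigma(x)\,dr/r$. With \eqref{max}, we find that the first term of the last display is at least $c\int_B\sup_{\rho\le r\le1}\Theta(x,r)^sd\sigma$. Taking the supremum over $B$,
\begin{equation}\label{rec}
\Xi_s(T)\le CI+C\big(|s|\kappa^2+(1+\kappa)T_0^{-1/2}\big)\Xi_s(T+T_0).
\end{equation}
Suppose that the last coefficient is at most $1/4$ and that $\Xi_s(T)=O(2^{T/T_0})$. Then $I<\infty$, and iterating \eqref{rec} gives $\Xi_s\le2CI$.

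\smallskip
{\bf Step 3: Conclusion.} For arbitrary $\kappa$, choose $T_0$ large and then $s<0$ close to $0$. Both conditions hold, so $\Xi_s$ is bounded. This says that the weights $\Theta(\cdot,r)$ belong to the Muckenhoupt class $A_{1+1/|s|}(\sigma)$, uniformly in $r$. (On balls of radius less than $r$, use doubling.) They thus satisfy a uniform reverse H\"older inequality with some exponent $s_0>1$. By \eqref{max}, $\Xi_{s_0}$ is bounded.

For $\kappa\le1$, the exponent $s_0$ can be chosen uniformly. Given $p>s_0$, choose $T_0$ and $\kappa$ so that the coefficient in \eqref{rec} is at most $1/4$ for all $s\in[s_0,p]$. The bound $\Theta(x,r)\le(r_0/r)^d\Theta(x,r_0)$ gives $\Xi_s(T)\lesssim e^{d(s-s')T}\Xi_{s'}(T)$ for $s>s'$. So the boundedness of $\Xi_{s'}$ implies that of $\Xi_s$ when $s-s'\le(\log2)/(dT_0)$. We reach $s=p$ in finitely many steps.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{Sreg}

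We need a square function estimate and an atomic decomposition.

\begin{Lemma}\label{square}
Let $h\ge0$ be bounded with compact support in $\Omega$, and let $v\in W_0$ solve $L^*v=h$. For $1<q\le2$ and every boundary ball $B$,
\[
\int_Bv^{q-2}|\nabla v|^2\delta w\lesssim\int_{CB}(\N v)^q\,d\sigma+\int_{2B}v^{q-1}h\,\delta.
\]
\end{Lemma}

\begin{proof}
Let $v_\epsilon=v+\epsilon$, and let $\1_B\le\zeta\le\1_{2B}$ be a cut-off. Take $g,J,E$ from Proposition \ref{approx}(a). Testing the equation with $v_\epsilon^{q-1}g\zeta^2\in W_0$ gives
\begin{multline*}
(q-1)\int v_\epsilon^{q-2}g\zeta^2\A\nabla v\cdot\nabla v=\int hv_\epsilon^{q-1}g\zeta^2\\
-\int\zeta^2v_\epsilon^{q-1}(J+wE)\cdot\nabla v-2\int v_\epsilon^{q-1}g\zeta\,\A\nabla\zeta\cdot\nabla v.
\end{multline*}
Since $\zeta^2(v_\epsilon^q-\epsilon^q)\in W_0$, the term containing $J$ equals $q^{-1}\int(v_\epsilon^q-\epsilon^q)J\cdot\nabla\zeta^2$. In the other two terms containing $\nabla v$, use the Cauchy-Schwarz inequality and absorb. Apart from the term with $h$, what remains is
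\[
\int_{2B}v_\epsilon^q\big(r_B^{-1}w+|E|^2\delta^{-k}\big)\lesssim\int_{CB}(\N v_\epsilon)^q\,d\sigma,
\]
by \eqref{carl}. Let $\epsilon\to0$.
\end{proof}

\begin{Lemma}\label{atoms}
Let $K\ge1$, and let $\g$ be a Haj\l asz gradient of $f\in\Lip_c(\Gamma)$. Then $f=\sum\lambda_ia_i$, where $\lambda_i\ge0$ and $a_i$ is an atom for a ball $B_i$. The function $\sum\lambda_i\1_{KB_i}$ is bounded on $\R^n$, has bounded support, and is at most $C_K\M\g$ on $\Gamma$.
\end{Lemma}

\begin{proof}
This is the usual Calder\'on-Zygmund decomposition. Let $f\not\equiv0$ be supported in a boundary ball $B_0$ of radius $r_0$. Telescoping averages gives $|f(x)-f(y)|\lesssim|x-y|(\M\g(x)+\M\g(y))$ on $\Gamma$, and $|f|\lesssim r_0\M\g$ on $B_0$. So $f$ is $C2^j$-Lipschitz outside the open set $O_j=\{x\in\Gamma\cap2B_0:\M\g(x)>2^j\}$.

Let $f_j$ be a $C2^j$-Lipschitz extension to $\Gamma$ of $f|_{\Gamma\setminus O_j}$. We can take $f_j=f$ for large $j$, and $f_j=0$ for $2^j<\inf_{2B_0}\M\g$. Then $f$ is a finite sum of the functions $f_{j+1}-f_j$, which vanish outside $O_j$. Cover $O_j$ by Whitney balls $B(x,\dist(x,\Gamma\setminus O_j)/10K)$ whose $K$-fold dilates have bounded overlap. A subordinate partition of unity splits $f_{j+1}-f_j$ into atoms with coefficients $C_K2^j$. Finally, $\sum_j2^j\1_{O_j}\lesssim\M\g$.
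\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Statements (1) and (3) follow from (2), Proposition \ref{dir} and (E3). We prove (2).

\smallskip
{\bf Step 1: Reduction.} Assume $(D_{p'})_{L^*}$. Decompose $f$ by Lemma \ref{atoms}, with $K$ large. Let $F_i,J_i,E_i$ be given by Proposition \ref{approx}(b) for $a_i$. Then $F=\sum\lambda_iF_i$ is a compactly supported Lipschitz extension of $f$, and the series converges in $W$. So $z=u_f-F$ belongs to $W_0$. Put $z_Q=\ell_Q^{-n-1}\int_{U_Q}|z|$. The Caccioppoli and Moser inequalities, together with $|\nabla F|\lesssim\sum\lambda_i\1_{CB_i}$, give
\[
\Nt(\nabla u_f)\lesssim\M\g+\sup_Qz_Q\1_{C\Delta_Q}.
\]
It suffices to bound the last term in $L^p$, with $Q$ restricted to a finite family. By duality, there are a function $\varphi\ge0$ with $\|\varphi\|_{p'}=1$ and disjoint sets $S_Q\subset C\Delta_Q$ such that this norm equals
\[
\sum_Qm_Qz_Q=\int|z|h,\qquad m_Q=\int_{S_Q}\varphi\,d\sigma,\qquad h=\sum_Qm_Q\ell_Q^{-n-1}\1_{U_Q}.
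\]
Let $\Phi=\sum_Qm_Q\ell_Q^{-d}\1_{\Delta_Q}$. For $\psi\ge0$ we have $\int\Phi\psi\,d\sigma\lesssim\int\varphi\,\M\psi\,d\sigma$, and so $\|\Phi\|_{p'}\lesssim1$.

\smallskip
{\bf Step 2: The adjoint problem.} Let $h'$ be either $h\1_{\{z>0\}}$ or $h\1_{\{z<0\}}$, and let $v\in W_0$ solve $L^*v=h'$. By (E2), $0\le v(X)\lesssim\int\Phi\,d\omega_*^X$. Since $\Phi$ is an increasing limit of functions in $\Lip_c(\Gamma)$, $(D_{p'})_{L^*}$ gives $\|\N v\|_{p'}\lesssim1$. Moreover,
\[
\int zh'=\int\A\nabla z\cdot\nabla v=-\int\A\nabla F\cdot\nabla v=-\sum_i\lambda_i\int wE_i\cdot\nabla v.
\]
Fix $1<q<\min(2,p')$. For any boundary ball $B$ we have
\[
\int_Bv^{q-1}h\,\delta\lesssim\int_{CB}(\N v)^{q-1}\Phi\,d\sigma.
\]
Therefore \eqref{carl}, Lemma \ref{square} and H\"older's inequality yield
\begin{align*}
\int w|E_i||\nabla v|&\le\Big(\int|E_i|^2v^{2-q}\delta^{-k}\Big)^{1/2}\Big(\int_{CB_i}v^{q-2}|\nabla v|^2\delta w\Big)^{1/2}\\
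&\lesssim\sigma(B_i)\Big(\fint_{C'B_i}(\N v+\Phi)^q\,d\sigma\Big)^{1/q}.
\end{align*}
Summing in $i$ and using $q<p'$, we get
\[
\Big|\int zh'\Big|\lesssim\int_\Gamma\M\g\,\big[\M\big((\N v+\Phi)^q\big)\big]^{1/q}d\sigma\lesssim\|\g\|_p.
\]
This proves $(R_p)_L$.

\smallskip
{\bf Step 3: The other implication.} This is the standard argument (see \cite{DaFM2,MT}). Assume $(R_p)_L$ and let $B=B(x_0,r_0)$. Choose $0\le f\le r_0$, $1$-Lipschitz, which vanishes on $CB$ and outside $C'B$, and equals $r_0$ on a boundary ball of radius $r_0$. Then $\1_{C'B}$ is a Haj\l asz gradient of $f$. By (E3), $u_f\approx G/\Theta(x_0,r_0)$ on $2B$.

For $x\in\Gamma\cap B$ we have $u_f(x)=0$. Summing oscillations along a Harnack chain towards $x$ gives $u_f(X)\lesssim\delta(X)\Nt(\nabla u_f)(x)$ on the cone at $x$. Hence
\[
\sup_{r\le r_0}\Theta(x,r)\lesssim\Theta(x_0,r_0)\,\Nt(\nabla u_f)(x).
\]
Taking $L^p$ averages over $B$ shows that $\omega\in RH_p$.
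\end{proof}

\section{Proof of Theorem \ref{T2}}

We now drop \HH, and assume that $(R_p)_L$ holds. For $f,\phi\in\Lip_c(\R^n)$, define the bilinear form $\mathcal E(f,\phi)=\int\A\nabla u_f\cdot\nabla\phi$. It depends only on the restrictions of $f$ and $\phi$ to $\Gamma$.

\begin{Lemma}\label{bilin}
We have $\mathcal E(f,f)\gtrsim\|f\|_{1/2}^2$ and $|\mathcal E(f,\phi)|\lesssim\|\g\|_p\|\phi\|_{p'}$ for every Haj\l asz gradient $\g$ of $f$.
\end{Lemma}

\begin{proof}
The first bound follows from $\mathcal E(f,f)=\int\A\nabla u_f\cdot\nabla u_f$ and (E1). For the second, replace $\phi$ by $\phi\,(1-\delta/\epsilon)_+$. By Fubini's theorem,
\[
|\mathcal E(f,\phi)|\lesssim\int_\Gamma\Nt(\nabla u_f)(x)\sup_{B(x,C\epsilon)}\big(|\phi|+\epsilon|\nabla\phi|\big)\,d\sigma(x).
\]
Let $\epsilon\to0$ and apply $(R_p)_L$.
\end{proof}

We use the BAUP criterion of David and Semmes \cite[Proposition II.3.18]{DS}. For integer $d$, call $(x,r)$ {\em $\epsilon$-good} if there is a union $\mathcal P$ of $d$-planes such that
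\[
\sup_{y\in\Gamma\cap B(x,r)}\dist(y,\mathcal P)+\sup_{y\in\mathcal P\cap B(x,r)}\dist(y,\Gamma)\le\epsilon r.
\]
The criterion states that $\Gamma$ is uniformly rectifiable if, for every $\epsilon>0$, the restriction of $d\sigma\,dr/r$ to the remaining pairs is a Carleson measure.

Let $m=\lceil d\rceil$. A boundary ball $B$ of radius $r$ is {\em $\eta$-invariant} if, for every $\chi\in C_c^2(B,\R^n)$ with $|\nabla\chi|\le1$ and $|\nabla^2\chi|\le1/r$, the matrix $r^{-d}\int\nabla\chi\,d\sigma$ has at least $m$ singular values that do not exceed $\eta$.

\begin{Lemma}\label{invar}
For every $\epsilon>0$ there is $\eta>0$ such that, if $B(x,2r)$ is $\eta$-invariant, then $d$ is an integer and $(x,r)$ is $\epsilon$-good.
\end{Lemma}

\begin{proof}
Otherwise, take counterexamples with $\eta\to0$, rescaled so that $x=0$ and $r=1$. A subsequence of the measures converges weakly to an Ahlfors regular measure $\sigma_\infty$, and the supports converge locally to its support $\Gamma_\infty$.

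Every matrix $\int\nabla\chi\,d\sigma_\infty$ with $\chi\in C^2_c(B(0,2),\R^n)$ has rank at most $n-m$. So the vectors $\int\nabla\varphi\,d\sigma_\infty$, with $\varphi\in C_c^2(B(0,2))$ scalar, are all orthogonal to a subspace $\V$ of dimension $m$. Thus $\sigma_\infty$ is invariant along $\V$ in $B(0,2)$, and $\Gamma_\infty$ coincides in that ball with a union of translates of $\V$. This forces $m\le d$, hence $m=d$. It also makes $(0,1)$ $\epsilon$-good far enough in the sequence, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Suppose that the conclusion fails. By Lemma \ref{invar} and the criterion, there is $\eta\in(0,1)$ such that the balls that are not $\eta$-invariant do not form a Carleson set. We choose, in this order, a small $\vartheta>0$, then $\varepsilon=\eta^2\vartheta^4$, an integer $N\ge4n\varepsilon^{-2}$, a small $\tau\le\varepsilon\vartheta$, and a large $\Lambda$. Implicit constants are independent of these five parameters. Constants $C_*$ may depend on $\vartheta$ and $N$, but not on $\tau$ or $\Lambda$.

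\smallskip
{\bf Step 1: A tree of bad cubes.} For each ball $B$, the ball $2B$ lies in a cube of comparable size from one of $3^n$ shifted dyadic grids of $\R^n$. Split the cubes obtained from the non-invariant balls according to the grid, and according to the residue of $\log_2(\text{side length})$ modulo a large integer. One of these families is still not Carleson. Take a large finite subfamily, and keep the cubes contained in a cube $R_0$ at which its Carleson constant is attained.

We obtain a finite family $\mathcal R$ of half-open dyadic cubes with largest element $R_0$, and a number $\Lambda$ as large as we wish, such that
\begin{equation}\label{Lam}
\sum_{R\in\mathcal R,\,R\subset R_1}\sigma(R)\le\Lambda\sigma(R_1)\quad(R_1\in\mathcal R),\qquad\text{with equality for }R_1=R_0.
\end{equation}
Each $R\in\mathcal R$ comes with a non-invariant ball $B_R$ of radius $r_R$, with $2B_R\subset R\subset CB_R$. Moreover $r_S\le\tau r_R$ when $S\subsetneq R$.

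Let $\chi_R$ be a map witnessing the non-invariance of $B_R$, and put $T_R=\fint_R\nabla\chi_R\,d\sigma$. By the singular value decomposition, there is a subspace $\V_R$ of dimension $m-1<d$ such that
\begin{equation}\label{sing}
|T_Rv|\gtrsim\eta\dist(v,\V_R)\qquad(v\in\R^n).
\end{equation}

The generation of $R$ is the number of cubes of $\mathcal R$ that strictly contain it. For some residue class of generations modulo $N$, the cubes in that class have total measure at most $\Lambda\sigma(R_0)/N$. Call these cubes and $R_0$ the {\em roots}. Let $\D(R)$ consist of the cubes $S\in\mathcal R$ with $S\subset R$ for which no root $R'$ satisfies $S\subset R'\subsetneq R$. This family spans at most $N$ generations. The {\em children} of $R$ are the maximal cubes of $\D(R)\setminus\{R\}$.

\smallskip
{\bf Step 2: Effective matrices.} For a bounded vector field $\xi$, define
\begin{equation}\label{mini}
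\mathfrak m_R(\xi)=\min_{c_S\in\R^n}\Big\{\int_R\Big|\xi+\sum_{S\in\D(R)}\nabla(c_S\cdot\chi_S)\Big|^2d\sigma+\sum_{S\in\D(R)}|c_S|^2\sigma(S)\Big\}.
\end{equation}
Then $\sqrt{\mathfrak m_R}$ is a Hilbertian seminorm, dominated by the norm of $L^2(R,\sigma)$. The minimizer satisfies
\begin{equation}\label{cS}
|c_S|\le2^N\|\xi\|_\infty.
\end{equation}
Indeed, replacing the coefficients of $S$ and of its subcubes by zero shows that $|c_S|\le\|\xi\|_\infty+\sum_{S'\supsetneq S}|c_{S'}|$.

For constant $v$, we have $\mathfrak m_R(v)=\sigma(R)\q_R[v]$, where $\q_R[v]=\q_Rv\cdot v$ and $\q_R$ is a symmetric matrix with $0\le\q_R\le I$. Define $\q_R^+$ on $R$ to be $\q_{R'}$ on each child $R'$, and $I$ elsewhere. Taking $c_R=0$ in \eqref{mini} gives $\q_R\le\fint_R\q_R^+d\sigma$. Two nonnegative matrices have a nonnegative Hilbert-Schmidt product, so in the Hilbert-Schmidt norm
\[
\int_R|\q_R^+-\q_R|^2d\sigma\le\int_R|\q_R^+|^2d\sigma-|\q_R|^2\sigma(R).
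\]
Summed over $\D(R')$, for a root $R'$, the right side telescopes to at most $n\sigma(R')$.

Call $R$ {\em stable} if $\fint_R|\q_R^+-\q_R|^2d\sigma\le\varepsilon^2$. The other cubes have total measure at most $n\varepsilon^{-2}(\Lambda/N+1)\sigma(R_0)$. For large $\Lambda$, it follows that
\begin{equation}\label{stable}
\sum_{R\text{ stable}}\sigma(R)\ge\tfrac12\Lambda\sigma(R_0).
\end{equation}

Let $R$ be stable. Suppose that $|c|\le1$, $|\xi|\lesssim1$ and $|\nabla\xi|\lesssim(\vartheta r_R)^{-1}$. The field $\xi+\nabla(c\cdot\chi_R)$ oscillates by $O(\tau/\vartheta)=O(\varepsilon)$ on each child. Take $c_R=c$ in \eqref{mini} and minimize inside each child. By stability, we get
\begin{equation}\label{step}
\frac{\mathfrak m_R(\xi)}{\sigma(R)}\le|c|^2+\fint_R\q_R\big[\xi+\nabla(c\cdot\chi_R)\big]\,d\sigma+C\varepsilon.
\end{equation}
For a constant unit vector $\xi=v$, this implies $0\le2c\cdot T_R\q_Rv+2|c|^2+C\varepsilon$. The choice $c=-\frac12T_R\q_Rv$ gives $|T_R\q_Rv|\lesssim\sqrt\varepsilon$. By \eqref{sing}, $\dist(\q_Rv,\V_R)\lesssim\vartheta^2$. Consequently
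\begin{equation}\label{degen}
\q_R[v]\lesssim\vartheta^2|v|^2\qquad\text{for }v\perp\V_R.
\end{equation}

\smallskip
{\bf Step 3: Oscillating functions with a small gradient.} Let $R$ be stable and $\rho=\vartheta r_R$. Let $\zeta\in C_c^\infty(B_R)$ be a cut-off equal to $1$ on $\frac12B_R$. Consider the finitely many functions
\[
\psi^0(X)=\rho\,\zeta(X)\cos(v\cdot X/\rho)\quad\text{and}\quad\psi^0(X)=\rho\,\zeta(X)\sin(v\cdot X/\rho),
\]
where $v$ runs over an orthonormal basis of $\V_R^\perp$.

For $x\in\Gamma$, the part of $B(x,\rho)$ within distance $s\rho$ of $x+\V_R$ has measure $O(s^{d-m+1}\rho^d)$. Since $d>m-1$, at least half of the measure of $B(x,\rho)$ lies at distance $\gtrsim\rho$ from $x+\V_R$. So one of our functions satisfies
\begin{equation}\label{osc}
\int_{\frac14B_R}\int_{B(x,\rho)}|\psi^0(x)-\psi^0(y)|^2\,d\sigma(y)\,d\sigma(x)\gtrsim\rho^{d+2}\sigma(R).
\end{equation}
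Its gradient is a bounded multiple of $v$ plus $O(\vartheta)$. Hence \eqref{step} with $c=0$ and \eqref{degen} give $\mathfrak m_R(\nabla\psi^0)\lesssim\vartheta^2\sigma(R)$. With the minimizing coefficients, put
\[
\psi_R=\psi^0+\sum_{S\in\D(R)}c_S\cdot\chi_S.
\]
The bound on $\mathfrak m_R$ gives $|c_R|\lesssim\vartheta$. By \eqref{cS}, the terms with $S\ne R$ add up to at most $C2^N\tau r_R\le\vartheta\rho$, if $\tau$ is small. So each difference in \eqref{osc} changes by $O(\vartheta\rho)$ when $\psi^0$ is replaced by $\psi_R$, and \eqref{osc} remains true. With $\phi_R=\psi_R/\rho$, Lemma \ref{bilin} now gives
\begin{equation}\label{three}
\mathcal E(\psi_R,\phi_R)\gtrsim\sigma(R),\qquad|\phi_R|\lesssim\1_R,\qquad\int|\nabla\psi_R|^2d\sigma\lesssim\vartheta^2\sigma(R).
\end{equation}
Moreover, $\psi_R=\sum_{S\in\D(R)}\psi_{R,S}$, where
\begin{equation}\label{pieces}
\psi_{R,S}\in C_c^2(B_S),\qquad|\nabla\psi_{R,S}|+r_S|\nabla^2\psi_{R,S}|\le C_*.
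\end{equation}
For unstable $R$, we set $\psi_R=\phi_R=0$.

\smallskip
{\bf Step 4: Random sums.} Let $(\epsilon_R)$ be independent random signs, and put $f=\sum\epsilon_R\psi_R$ and $\phi=\sum\epsilon_R\phi_R$. By \eqref{stable} and \eqref{three},
\begin{equation}\label{lower}
\E\,\mathcal E(f,\phi)=\sum_R\mathcal E(\psi_R,\phi_R)\gtrsim\Lambda\sigma(R_0).
\end{equation}
We claim that
\[
\g(x)=\1_{R_0}(x)\Big(C_*+\max_J\Big|\sum_{R\text{ of generation}\,\le J}\epsilon_R\nabla\psi_R(x)\Big|\Big)
\]
is a Haj\l asz gradient of $f$. Since $f=0$ outside $R_0$, it suffices to estimate $f(y)-f(x)$ for $x\in R_0$. Each cube $S$ occurs in at most $N$ of the terms $\psi_{R,S}$. The terms with $r_S\le|x-y|$ contribute at most $C_*|x-y|$, by \eqref{pieces} and two geometric series.

A term with $r_S>|x-y|$ contributes only if $x\in2B_S\subset S$. The cubes containing $x$ with $r_S>|x-y|$ are exactly those up to some generation $J$. By Taylor's formula, they contribute
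\[
\sum_{S\text{ of generation}\,\le J}\ \sum_R\epsilon_R\nabla\psi_{R,S}(x)\cdot(y-x)+O(C_*|x-y|).
\]
Adding the missing terms $\psi_{R,S}$ with $R$ of generation at most $J$ adds at most $N^2$ terms that are nonzero at $x$. The claim follows.

We now use the John-Nirenberg inequality on the tree $\mathcal R$. If $\beta_R\ge0$ and $\sum_{R\subset R_1}\beta_R\sigma(R)\le K\sigma(R_1)$ for all $R_1\in\mathcal R$, then
\begin{equation}\label{JN}
\int\Big(\sum_R\beta_R\1_R\Big)^sd\sigma\le C_sK^s\sigma(R_0)\qquad(0<s<\infty).
\end{equation}
With $\beta_R=1$, \eqref{Lam} and Khintchine's inequality, this gives $\E\|\phi\|_{p'}^{p'}\lesssim\Lambda^{p'/2}\sigma(R_0)$.

Next, if $R'$ lies $N$ generations below $R$, put $\beta_{R'}=\sup_{R'}|\nabla\psi_R|^2$. Put $\beta_{R'}=0$ if there is no such $R$. Then $\sum|\nabla\psi_R|^2\le C_*+\sum\beta_{R'}\1_{R'}$. By \eqref{pieces}, $|\nabla\psi_R|^2$ oscillates on $R'$ by at most $C_*\tau$, which is less than $\vartheta^2$ if $\tau$ is small. So \eqref{three} and \eqref{Lam} show that \eqref{JN} applies with $K=C\vartheta^2\Lambda+C_*$. Here $C_*$ accounts for the first $N$ generations inside $R_1$. The inequalities of Doob and Khintchine then yield
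\[
\E\|\g\|_p^p\lesssim(\vartheta^2\Lambda+C_*)^{p/2}\sigma(R_0).
\]
Combining these bounds with \eqref{lower}, Lemma \ref{bilin} and H\"older's inequality, we obtain
\[
\Lambda\le C(\vartheta^2\Lambda+C_*)^{1/2}\Lambda^{1/2},
\]
where $C$ does not depend on $\vartheta$ or $\Lambda$. This is false for $\vartheta$ small and then $\Lambda$ large.
\end{proof}

\section{DKP Matrices and Lipschitz Graphs}

It remains to check \HH{} in the situations of the corollaries.

\begin{proof}[Proof of Corollary \ref{C1}]
Necessity is Theorem \ref{T2}. Suppose that $\Gamma$ is uniformly rectifiable and that $A=B+C$ is a DKP matrix. In the definition of $\gamma(x,r)$, let $M$ be the constant matrix equal to the average of $A$ on $\W(x,r)$, or $M=I$ if this set is empty. It satisfies \eqref{ellip}. The points of $\W(x,r)$ can be joined by Harnack chains in a region $\W^*(x,r)=B(x,Kr)\cap\{\delta>r/K\}$. Poincar\'e's inequality therefore gives
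\begin{equation}\label{last}
\gamma(x,r)^2\lesssim\alpha(x,r)^2+\int_{\W^*(x,r)}\big(\delta|\nabla B|+|C|\big)^2\delta^{-n}dX.
\end{equation}
Tolsa's theorem and Fubini's theorem imply \HH, and Theorem \ref{T1}(1) applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
By Theorem \ref{T1}(3), it suffices to verify \HH{} with a constant $O(\kappa)$.

In case (1) we have $\alpha=0$, and $D$ is a constant multiple of $|t|$. If $|t||\nabla B|\in CM(\kappa)$, use \eqref{last}. If $B$ has the form \eqref{block}, let $M(\theta)$ be the matrix \eqref{block} with $B_1,B_2,B_3,b_4$ replaced by their averages on $\W(x,r)$. Then $M$ is $O(\kappa)$-close to $A$ in $L^2$ average on $\W(x,r)$. Hence its coefficients are bounded, it is Lipschitz, and for small $\kappa$ it is elliptic. After decreasing $\lambda$, it defines a model, and \eqref{last} holds with $\nabla(B_1,B_2,B_3,b_4)$ in place of $\nabla B$.

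In case (2) we take $M=I$, so that $\gamma=\alpha$. The measure $\sigma$ is the image of $\varrho(y)\,dy$ under the graph map, with $|\varrho-1|\lesssim\kappa$. Compare it with the image of $\bar\varrho\,dy$ under the best local affine approximation of this map, where $\bar\varrho$ is a local average of $\varrho$. This bounds $\alpha$ by the Dorronsoro number of the map plus the normalized norm of $\varrho-\bar\varrho$ in the dual of the Lipschitz functions, as in \cite[Section 4]{To}. By Dorronsoro's theorem and Littlewood-Paley theory, both satisfy the Carleson condition with constant $O(\kappa)$.
\end{proof}

\end{document}
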